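\documentclass[12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title[Pisot and Salem Substitutions along Polynomials]{Pisot and Salem Substitutions along Polynomials: Equidistribution, Primes and M\"obius Orthogonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,T)$ be the subshift of a primitive substitution whose length sequences are governed by a Pisot or a Salem number, and let $P$ be an integer polynomial of any positive degree.
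We prove that ergodic averages at the times $P(n)$, and at the times $P(p)$ with $p$ prime, converge at every point, and that $F(T^{P(n)}y)$ is orthogonal to the M\"obius function for every continuous $F$ and every $y$.
The class includes all irreducible Salem substitutions, which are weakly mixing.
As a consequence, every Fibonacci-automatic sequence is M\"obius orthogonal along every polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Sarnak's conjecture \cite{Sarnak} predicts that every deterministic sequence $(x_n)$ satisfies
\begin{equation}\label{eqMRP}
\sum_{n\le N}\mu(n)x_n=o(N)\qquad(N\to\infty).
\end{equation}
M\"ullner \cite{Mullner} proved this for automatic sequences.
Drmota, M\"ullner and Spiegelhofer \cite{DMS1} proved it for the parity of the Zeckendorf sum of digits, which is morphic but not automatic, and asked for an extension to Fibonacci-automatic and to general morphic sequences.
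They later obtained a prime number theorem for the Zeckendorf sum of digits \cite{DMS2}.

Zero entropy gives no information about a polynomial subsequence $(x_{P(n)})$.
Bourgain's theorem \cite{Bourgain} describes almost every orbit of a dynamical system at polynomial times, but it says nothing about a prescribed orbit, and both convergence and \eqref{eqMRP} can fail along the squares for Toeplitz sequences \cite{KLR}.
For the sum of digits, the distribution along polynomials is the third problem of Gelfond \cite{Gelfond}.
Squares were treated by Mauduit and Rivat \cite{MR}, automatic sequences along squares by Adamczewski, Drmota and M\"ullner \cite{ADM}, and the Thue--Morse sequence along cubes by Spiegelhofer \cite{Cubes}.
M\"ullner and Shubin \cite{MS} mention a recent preprint announcing a full solution of Gelfond's problem; we have not seen it, and we claim no priority for integer bases.
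Beyond integer bases, Drmota, M\"ullner and Rivat \cite{DMR} treat the sum of digits in linear recurrence bases whose leading coefficient is large in terms of $\deg P$.
On the dynamical side, Kasprzak \cite{Kasprzak} obtains results at every point under strong rigidity assumptions.

In this article we treat all polynomials for a whole class of substitutions, without assuming any additive or group structure.
Let $\sigma$ be a primitive substitution with Perron eigenvalue $\lambda>1$.
We call $\sigma$ a \emph{Pisot--Salem substitution} if the other conjugates of $\lambda$ have modulus at most $1$, and if for every letter $a$ the lengths $|\sigma^j(a)|$ eventually satisfy the recurrence given by the minimal polynomial of $\lambda$.
The second condition always holds when the characteristic polynomial of $\sigma$ is irreducible.
Substitutions of constant length and the substitution of \cite{DMS1} are reducible examples.
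Recall that a multiplicative function is \emph{aperiodic} if it has mean zero on every arithmetic progression, as $\mu$ does.

\begin{theorem}\label{Thmain}
Let $(X,T)$ be the subshift of a Pisot--Salem substitution, let $F\in C(X)$, and let $P\in\Z[t]$ be non-constant. Then the averages
\begin{equation}\label{eqTh1}
\frac1N\sum_{n\le N}F\bigl(T^{P(n)}y\bigr)
\qquad\text{and}\qquad
\frac1{\pi(N)}\sum_{p\le N}F\bigl(T^{P(p)}y\bigr)
\end{equation}
converge uniformly in $y\in X$. For every bounded aperiodic multiplicative function $\mathbf u$ we have, uniformly in $y\in X$,
\begin{equation}\label{eqTh2}
\sum_{n\le N}\mathbf u(n)F\bigl(T^{P(n)}y\bigr)=o(N).
\end{equation}

Suppose in addition that $(X,T)$ is totally ergodic for its unique invariant measure.
Then both limits in \eqref{eqTh1} equal $\int F$, with error $O(\exp(-c\sqrt{\log N}))$ if $F$ is locally constant.
If also $\int F=0$, then \eqref{eqTh2} holds for all bounded multiplicative functions.
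\end{theorem}

The theorem also has consequences for sequences that are not primitive.
The case $P(n)=n$ of the following statement is the second problem of \cite[Section~5]{DMS1}.

\begin{corollary}\label{CorFib}
Let $(x_n)$ be a complex sequence computed by a finite automaton from the Zeckendorf expansion of $n$, and let $P\in\Z[t]$ be non-constant and nonnegative on the positive integers. Then $\sum_{n\le N}\mu(n)x_{P(n)}=o(N)$.
\end{corollary}

\begin{remark}
The substitution $1\mapsto12$, $2\mapsto14$, $3\mapsto2$, $4\mapsto3$ has the Salem polynomial $t^4-t^3-t^2-t+1$, and its subshift is weakly mixing (see \cite{BS2}).
By Theorem~\ref{Thmain}, all its orbits are equidistributed along every non-constant polynomial, at integers and at primes.
Salem substitutions are not weakly mixing at a power rate \cite{BMS}.
Thus the uniform power saving for Fourier coefficients, on which the method of Mauduit and Rivat rests, is not available for them.
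\end{remark}

The proof of Theorem~\ref{Thmain} has three main steps.
First we show that a substitution sequence is almost invariant, in every Gowers norm, under most of its return times.
Next we show that along a polynomial all digits outside one thin window can be eliminated, so that only a Gowers norm of this window remains.
Together these facts allow us to replace the sequence by one with few frequencies, and the third step is the circle method.

The elimination of digits by repeated use of the Cauchy--Schwarz inequality, ending in a Gowers norm, is due to Spiegelhofer \cite{Level} for arithmetic progressions; see also \cite{Cubes,DMS2}.
Our induction for polynomials is in the spirit of Bergelson's PET induction \cite{Bergelson}.
The use of return words to bound twisted sums, together with the Erd\H os--Kahane counting argument, comes from Bufetov and Solomyak \cite{BS1}.

Section~\ref{sec2} collects preliminaries.
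Section~\ref{sec3} contains the estimate for Gowers norms and Section~\ref{sec4} the induction for polynomials.
They are combined in Section~\ref{sec5}.
The circle method is applied in Section~\ref{sec6}, and Theorem~\ref{Thmain} and Corollary~\ref{CorFib} are deduced in Section~\ref{sec7}.

We write $d=\deg P$, $e(x)=e^{2\pi ix}$, $[Z]=\{1,\dots,\lfloor Z\rfloor\}$ and $\widehat G(\alpha)=\sum_xG(x)e(-\alpha x)$.
Averages are denoted by $\E$, and $\|x\|$ is the distance from a number or vector $x$ to the integer lattice.
The positive constants $c,C$ may change from line to line.
They and the implied constants may depend on $\sigma$, $F$, $P$ and on previously fixed parameters, but never on $y$ or on $N$, which is always large.

\section{Tiles and Frequencies}\label{sec2}

\subsection*{Tiles}
By linearity and uniform approximation we may assume that $F$ is real and locally constant with $|F|\le1$.
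After a shift, $F$ depends only on coordinates with nonnegative index.
We call $f(x)=F(T^xy)$, $x\in\Z$, an \emph{orbit sequence}.
Translates of orbit sequences are orbit sequences.

We use return words as in \cite{Durand}.
Replace $\sigma$ by a power such that, for some letter $a$, the word $\sigma(a)$ begins with $a$ and contains $va$ for each of the finitely many first return words $v$ to $a$.
Each $\sigma(v)$ is then a concatenation of return words.
By compactness, an orbit sequence comes with nested partitions of $\Z$ into intervals that correspond to the words $\sigma^{j+j_0}(v)$.
We call these the \emph{tiles of level $j\ge0$ and type $v$}, and their left endpoints the \emph{cut points} of level $j$.
For a suitable fixed $j_0$ the following hold.
\begin{itemize}
\item A tile of level $j$ and type $v$ has length $\ell_j(v)\asymp\lambda^j$. Up to translation, its subdivision and the values of $f$ on it depend only on $j$ and $v$.
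\item Every tile of level $j+1$ begins with a tile of level $j$ of one fixed type $v_0$, and it contains a non-final tile of level $j$ of each type.
\item A pattern of tiles of total length $Y$ recurs with gaps $O(Y)$.
\item There are $a_v\in\Q(\lambda)$ with $\ell_j(v)=\operatorname{Tr}(a_v\lambda^j)$ for all $j\ge0$.
\end{itemize}
Let $s$ be the degree of $\lambda$.
The group generated by the $a_v$ is stable under multiplication by $\lambda$, and we identify it with $\Z^s$.
Multiplication by $\lambda$ becomes an integer matrix $A$ with irreducible characteristic polynomial, and the trace becomes an integer row vector $L$.
Thus $\ell_j(v)=LA^ja_v$.
We write $|A|\ge\lambda$ for the operator norm of $A$.

Let $A\theta=\lambda\theta$ with $L\theta=1$, and put $\theta_j=\lambda^{-j}\theta$.
We have $\R^s=\R\theta\oplus E$, where $E$ is invariant and the powers of $A$ are bounded on $E$.
This is where the assumption on the conjugates enters.
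For $u=b\theta+u'$ with $u'\in E$ we get
\begin{equation}\label{eqsplit}
A^ju=b\lambda^j\theta+O(|u'|),\qquad LA^ju=b\lambda^j+O(|u'|).
\end{equation}
Since $E\cap\Z^s=\{0\}$, it follows that for large $j$ the map $LA^j$ is injective on the integer vectors with $u'=O(1)$.
The coordinates of $\theta$ form a basis of $\Q(\lambda)$, so Liouville's inequality gives
\begin{equation}\label{eqLiou}
|\langle\mathbf k,\theta\rangle|\gg|\mathbf k|^{1-s}\qquad(\mathbf k\in\Z^s\setminus\{0\}).
\end{equation}

Let $g_j=\gcd_v\ell_j(v)$. This is also the greatest common divisor of the entries of $LA^j$, and $g_j\mid g_{j+1}$.

\begin{lemma}\label{Legcd}
There is a finite set $\cP$ of primes such that $v_p(g_j)\gg j$ for $p\in\cP$ and large $j$, while the part of $g_j$ coprime to $\cP$ is eventually constant.
\end{lemma}

\begin{proof}
If $p\nmid\det A$, then $v_p(g_j)$ is constant.
The rows $LA^j,\dots,LA^{j+s-1}$ form the product of a fixed nonsingular integer matrix with $A^j$.
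So if $v_p(g_j)$ is unbounded, some power of $A$ is divisible by $p$, and $v_p(g_j)$ grows linearly.
\end{proof}

\subsection*{Twisted sums}
For real $\alpha$ we set
\[
\Delta_j(\alpha)=\E_v\sin^2(\pi\alpha\ell_j(v))\asymp\|\alpha LA^j\|^2 .
\]
Note that $1-\Delta_j$ is the Fourier transform of a probability measure supported on $0$ and the points $\pm\ell_j(v)$.

\begin{lemma}\label{Letwist}
Let $I$ be a tile of level $j\ge k$ and let $b\in\Z$. Then
\[
\mathop{\E}_{x\in I,\ x\equiv b\,(g_k)}f(x)e(\alpha x)\ll\exp\Bigl(-c\sum_{k\le i<j}\Delta_i(\alpha)\Bigr).
\]
For $\alpha=0$ this average equals $f_k(b)+O(e^{-c(j-k)})$, where $f_k(b)$ is the mean value of $f$ on $b+g_k\Z$.
\end{lemma}

\begin{proof}
All cut points of level $k$ are congruent modulo $g_k$.
So the modulus of the average over a tile of level $i\ge k$ depends only on its type; let $m_i$ be the maximum over the types.
For every $v$, a tile of level $i+1$ contains two tiles of level $i-1$ and type $v_0$ at distance $\ell_i(v)$.
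As $|1+e(t)|\le2-\sin^2\pi t$, we get $m_{i+1}\le(1-c\Delta_i)m_{i-1}$ for $i>k$.
Together with $m_{i+1}\le m_i$ this gives the first claim.
The second follows from the Perron--Frobenius theorem for the frequencies of the types.
\end{proof}

Write $\alpha LA^j=K_j+e_j$, where $K_j$ is a nearest integer vector.
We call $K_{j+1}-K_jA=e_jA-e_{j+1}$ the \emph{jump} of $\alpha$ at level $j$.
It has $O(1)$ possible values, and there is $c_0>0$ such that it vanishes if $\Delta_j,\Delta_{j+1}<c_0$.

\begin{lemma}\label{LeEK}
\begin{enumerate}
\item[(a)] For any set $S$ of levels, the set of $\alpha\in[0,1]$ with $\Delta_j(\alpha)<c_0$ for all $j\in[0,J]\setminus S$ has measure $\ll C^{|S|}\lambda^{-J}$.
\item[(b)] If $(\alpha-\alpha')g_j$ is rational with denominator $q>1$, then $\alpha$ and $\alpha'$ have different jumps at some level in $[j,j+C\log q]$.
\end{enumerate}
\end{lemma}

\begin{proof}
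In (a) there are $\ll C^{|S|}$ choices for $K_0$ and the jumps. These determine $K_J$, and hence $\alpha$ up to $O(\lambda^{-J})$.
In (b) the vector $e_j-e_j'$ is nonzero and lies in $q^{-1}\Z^s$.
If the next $l$ jumps agree, then $(e_j-e_j')A^l\theta=O(1)$, and \eqref{eqLiou} gives $\lambda^l\ll q^s$.
\end{proof}

\subsection*{Polynomials modulo one}
We use three classical results of Weyl and Vinogradov type.
For (a) see \cite[Proposition~4.3]{GT}, for (b) see \cite[Section~4]{GT} or the Vinogradov lemma in \cite[Section~2]{MSTT}, and for (c) see \cite{Schmidt}, from whose case $D=1$ the general case follows by induction.

\begin{lemma}\label{LeWeyl}
Let $\varphi(z)=\sum_{l=0}^d\alpha_lz^l$ be real, $0<\delta<1/2$, and $Z\ge\delta^{-C}$.
\begin{enumerate}
\item[(a)] If $|\E_{z\in[Z]}e(\varphi(z))|\ge\delta$, there is $1\le q\le\delta^{-C}$ with $\|q\alpha_l\|\le\delta^{-C}Z^{-l}$ for $1\le l\le d$.
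\item[(b)] If $\eta\le\delta^C$ and $\|\varphi(z)\|\le\eta$ for at least $\delta Z$ values $z\in[Z]$, there is $1\le q\le\delta^{-C}$ with $\|q\alpha_l\|\le\eta\delta^{-C}Z^{-l}$ for $0\le l\le d$.
\item[(c)] Given reals $\xi_1,\dots,\xi_D$ and exponents $1\le l_i\le d$, there is $1\le q\le\delta^{-C(d,D)}$ with $\|\xi_iq^{l_i}\|\le\delta$ for all $i$.
\end{enumerate}
\end{lemma}

The case $l=0$ of (b) follows from the other cases and one good value of $z$, and it is trivial for $\eta>\delta^C$.
Applying it to one variable at a time, and fixing $q$ by the pigeonhole principle, we obtain the same conclusion for the constant term of a polynomial on $[Z]^K$, with $C=C(d,K)$.

\begin{lemma}\label{Ledense}
Let $\xi,\xi'\in\R^s$, let $\delta$ be small, and let $\delta^{-2s-2}\le Z^{1/4}$.
Suppose that $\|\langle\mathbf k,\xi\rangle+\langle\mathbf k',\xi'\rangle\|\ge Z^{-1/4}$ for all integer vectors with $\mathbf k\ne0$ and $|\mathbf k|,|\mathbf k'|\le\delta^{-2s-2}$.
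Then for every $x\in\R^s$ there is an integer $|z|\le Z^{1/2}$ with $\|z\xi-x\|\le\delta$ and $\|z\xi'\|\le\delta$.
\end{lemma}

\begin{proof}
Let $\psi$ be the product of $s$ periodic triangle functions of radius $\delta$ and integral $1$.
Average $\psi(z\xi-x)\psi(z\xi')$ with Fej\'er weights on $|z|\le Z^{1/2}$, and expand into a Fourier series.
The terms with $\mathbf k=0$ are nonnegative and contribute at least $1$.
The other terms in the stated range contribute $O(\delta^{-2s}Z^{-1/2})$, and the remaining ones $O(\delta)$.
So the average is positive.
\end{proof}

\section{Gowers Norms and Return Times}\label{sec3}

Let $r\ge2$ and $\beta=(r+1)/2^r$.
For $z\in\Z^{r+1}$ and $\omega\in\{0,1\}^r$ put $z_\omega=z_0+\omega_1z_1+\dots+\omega_rz_r$.
For real functions on $\Z$ the Gowers inner product and norm are
\[
\langle G_\omega\rangle=\sum_z\prod_\omega G_\omega(z_\omega),\qquad\|G\|_{U^r}=\langle G,\dots,G\rangle^{1/2^r}.
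\]
We use the same notation, with integrals, for functions on $\R$.
We have the Gowers--Cauchy--Schwarz inequality $|\langle G_\omega\rangle|\le\prod\|G_\omega\|_{U^r}$.
The usual complex norm is invariant under multiplication by characters, so $\|\phi G\|_{U^r}\le\|\widehat\phi\|_1\|G\|_{U^r}$.

We need two consequences.
Suppose that $G_1,\dots,G_n$ are supported in intervals of length $O(Y)$, and that any interval of length $Y$ meets $O(1)$ of these. Then
\begin{equation}\label{eqpieces}
\|G_1+\dots+G_n\|_{U^r}\ll n^\beta\max_k\|G_k\|_{U^r},
\end{equation}
because only $O(n^{r+1})$ of the inner products in the expansion are nonzero.
Secondly, expanding and cancelling the odd terms gives Hanner's inequality (compare \cite{Hatami}):
\begin{equation}\label{eqHanner}
\|G+G'\|_{U^r}^{2^r}+\|G-G'\|_{U^r}^{2^r}\le\bigl(\|G\|_{U^r}+\|G'\|_{U^r}\bigr)^{2^r}+\bigl(\|G\|_{U^r}-\|G'\|_{U^r}\bigr)^{2^r}.
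\end{equation}

In the next lemma only the Gowers norms of the functions $b_v$ are controlled. This is what allows us to iterate it.

\begin{lemma}\label{LeGowers}
Given $r$ and $C_0$, there is $C$ such that the following holds for every $\kappa>0$ and all $B\ge B_0(r,C_0,\kappa)$.
Let $i\ge0$, and for each type $v$ let $b_v$ be a real function supported in $[-C_0\lambda^i,C_0\lambda^i]$ with $\|b_v\|_{U^r}\le1$.
For a tile $I$ of level $i+B$ let
\[
G_I=\sum b_v(\cdot-p),
\]
where the sum runs over the tiles of level $i$ in $I$, with types $v$ and cut points $p$.
Let $\nu$ be the probability measure with $\widehat\nu=1-\E_{i\le j<i+B}\Delta_j$. Then
\[
\|G_I\|_{U^r}\le C\lambda^{\beta B},\qquad\|G_I-G_I*\nu\|_{U^r}\le\kappa\lambda^{\beta B}.
\]
\end{lemma}

\begin{proof}
The first bound is \eqref{eqpieces}.
For the second, let $G$ be the corresponding sum over all tiles of level $i$ in $\Z$, and put $G_t=G(\cdot+t)$ and $\phi_{x,Y}=\phi((\cdot-x)/Y)$.

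\emph{Step 1: a monotone quantity.}
Consider the measure
\[
\Theta=\lambda^{i(r+1)}\sum_{z}\prod_\omega G(z_\omega)\,\delta_z
\]
on $\R^{r+1}$.
If $Y\ge\lambda^i$ and $\Psi$ is smooth and supported in any unit cube, then
\begin{equation}\label{eqdistr}
Y^{-r-1}\int\Psi(z/Y)\,d\Theta(z)\ll\|\widehat\Psi\|_1 .
\end{equation}
Indeed, only $O(Y/\lambda^i)$ tiles matter at each vertex, and a character of $z$ is a product of characters of the $z_\omega$. So \eqref{eqdistr} follows from Fourier inversion and \eqref{eqpieces}.

Let $\gamma_Y$ be the Gaussian probability density on $\R^{r+1}$ proportional to $\prod_\omega\exp(-z_\omega^2/Y^2)$, and let $\mathcal A(Y)=\sup|\Theta*\gamma_Y|$.
By the semigroup property $\mathcal A$ is nonincreasing, and $\mathcal A(\lambda^i)\ll1$ by \eqref{eqdistr}.
Each value of $\Theta*\gamma_Y$ is a Gowers inner product of Gaussian cutoffs of $G$.
By the Gowers--Cauchy--Schwarz inequality, therefore,
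\[
\mathcal A(Y)=\sup_{x\in\R}\,(\Theta*\gamma_Y)(x,0,\dots,0).
\]
Call a level $j\ge i+k$ \emph{$k$-stable} if $\mathcal A(\lambda^{j-k})-\mathcal A(\lambda^j)\le1/k$.
All but $O(k^2)$ levels $j\ge i$ are $k$-stable.

\emph{Step 2: invariance at stable levels.}
Fix $\phi^0\in C_c^\infty(\R)$ whose integer translates sum to $1$, and fix $\kappa'>0$.
We claim that there is $k$, independent of $i$ and the $b_v$, such that for every $k$-stable $j$, every $t=\ell_j(v)$ and every $x$,
\begin{equation}\label{eqlocal}
\|\phi^0_{x,\lambda^j}(G-G_t)\|_{U^r}\le\kappa'\lambda^{\beta(j-i)}.
\end{equation}
Suppose not, and take a sequence of counterexamples with $k\to\infty$.
Put $Y=\lambda^j$ and choose $x_0$ with $(\Theta*\gamma_Y)(x_0,0,\dots,0)\ge\mathcal A(Y)-1/k$.
Since patterns recur, we may assume that \eqref{eqlocal} fails at a point $x=x_0+O(Y)$.
Pass to a subsequence along which $(x-x_0)/Y$ and $t/Y$ converge and $\mathcal A(Y)\to\mathcal A_\infty$.
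For the rest of this step we abbreviate $\phi_{x_0,Y}G$ to $\phi G$, and we divide norms by $(Y/\lambda^i)^\beta$ and inner products by $(Y/\lambda^i)^{r+1}$.

The function $\mathcal A(\lambda^{j-k})-\Theta*\gamma_{\lambda^{j-k}}$ is nonnegative, and a Gaussian average of it, of width $\sim Y$ around $(x_0,0,\dots,0)$, is at most $2/k$.
After rescaling by $Y$ it therefore tends to $0$ in $L^1_{\rm loc}$.
By \eqref{eqdistr}, the rescaled measures $\Theta$ tend to the constant $\mathcal A_\infty$ as distributions.
Hence, for all $\phi_\omega\in C_c^\infty(\R)$,
\begin{equation}\label{eqfactor}
\langle\phi_\omega G\rangle\to\mathcal A_\infty\langle\phi_\omega\rangle,\qquad\langle\phi_\omega G_t\rangle\to\mathcal A_\infty\langle\phi_\omega\rangle .
\end{equation}

Let $U\subset\R$ be the largest open set such that $\|\phi(G-G_t)\|_{U^r}\to0$ for all $\phi\in C_c^\infty(U)$.
A tile of level $j$ and type $v$ and its successor both begin with a tile of level $j-1$ and type $v_0$.
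So $G=G_t$ on an interval of length $\gg Y$ at distance $O(Y)$ from $x_0$.
After passing to a further subsequence, $U$ is nonempty.

Suppose that a component of $U$ has an endpoint $b\in\R$.
Choose $h$ with $b+h,\dots,b+rh\in U$.
Let $\phi$ be supported close to $b$, and put $\phi_\omega=\phi(\cdot-|\omega|h)$ and $a=\mathcal A_\infty^{1/2^r}\|\phi\|_{U^r}$.
By \eqref{eqfactor}, the norms of all $\phi_\omega G$ and $\phi_\omega G_t$ tend to $a$, and both inner products tend to $a^{2^r}$.
For $\omega\ne0$ the support of $\phi_\omega$ lies in $U$, so in the second inner product we may replace $G_t$ by $G$ at these vertices.
Adding the two inner products and applying the Gowers--Cauchy--Schwarz inequality, we find
\[
\|\phi(G+G_t)\|_{U^r}\ge2a-o(1).
\]
Now \eqref{eqHanner} gives $\|\phi(G-G_t)\|_{U^r}\to0$.
Thus $b\in U$, which is absurd.
So $U=\R$, and this contradicts the failure of \eqref{eqlocal}.

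\emph{Step 3.}
Let $j<i+B$ be $k$-stable and $t=\ell_j(v)$.
Cut $G_I-G_I(\cdot+t)$ into $O(\lambda^{i+B-j})$ pieces with the translates of $\phi^0$ at scale $\lambda^j$.
All but $O(1)$ of the pieces are bounded by \eqref{eqlocal}, and the others have norm $O(\lambda^{\beta(j-i)})$.
By \eqref{eqpieces} the total norm is $\ll\kappa'\lambda^{\beta B}+\lambda^{\beta(j-i)}$.
Averaging over all $j$ and $v$ gives $\|G_I-G_I*\nu\|_{U^r}\ll(\kappa'+k^2/B)\lambda^{\beta B}$, which proves the lemma.
\end{proof}

\section{Linearizing Polynomials}\label{sec4}

The digits of an integer $x$ just below level $j$ will be read off from $x\theta_j\bmod\Z^s$.
For a polynomial $Q$ we cannot make $Q(n)\theta_j$ linear on a single progression for all $j$ at once.
Instead we construct a generalized progression that has, for each $j$, one direction in which $Q(n)\theta_j$ is linear with constant slope.

Fix a small $\rho_0>0$, and let $N^{1/3}\le N'\ll N$.
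Call a real polynomial of degree $d$ \emph{free} if its leading coefficient $\alpha$ satisfies
\[
\|q\alpha\|\ge N^{\rho_0}N'^{-d}\qquad(1\le q\le N^{\rho_0}).
\]
A monomial is \emph{nonlinear} if its total degree is at least $2$.

\begin{lemma}\label{LeLin}
Let $Q,Q^*\in\Z[t]$ have degree $d$, and let $i_*\le J\le(d+2)\log_\lambda N$.
There are $K$ and $\rho>0$, depending only on $A$, $d$ and $\rho_0$, and random integers $n,h_1,\dots,h_K$ with the following properties.
\begin{enumerate}
\item[(i)] For every fixed $z\in\Z^K$ with $|z|\le N^\rho$, the law of $n+h\cdot z$ is within $O(N^{-\rho})$ of the uniform law on $[N']$ in total variation.
\item[(ii)] If $\varphi$ is free, $k\le K$, $1\le m\le N^\rho$ and $\eta\ge N^{-\rho}$, then
\[
\Prob\bigl(\|mh_k\varphi'(n)\|\le\eta\bigr)\ll\eta.
\]
\item[(iii)] For $R\in\{Q,Q^*\}$ and $0\le j\le J$ there is $k=k(R,j)$ such that, in the polynomial $z\mapsto R(n+h\cdot z)\theta_j$, every nonlinear monomial containing $z_k$ has a coefficient within $O(N^{-\rho})$ of $\Z^s$. For $(R,j)=(Q,i_*)$ this holds for all nonlinear monomials.
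\end{enumerate}
\end{lemma}

\begin{proof}
We consider \emph{states}.
A state consists of $\rho$ and random $n,h_1,\dots,h_K$ satisfying (i) and (ii).
In addition, each direction $h_k$ carries a nonrandom \emph{rank} $d_k\in\{0,\dots,d\}$ and a nonrandom list of pairs $(R,j)$.
For the pairs on this list, all nonlinear monomials of degree greater than $d_k$ in $z_k$ must have coefficients within $O(N^{-\rho})$ of $\Z^s$.
This condition is empty for rank $d$.

\emph{The initial state.}
Let $n$ be uniform on $[N']$, and let $h_1$ be independent of $n$ and uniform on $[N'N^{-\rho_0/2}]$.
Then (i) holds for small $\rho$.
If $|\E\,e(mh_1\varphi'(n))|\ge\delta$, then $\|m\varphi'(n)\|\ll N^{\rho_0/2}/(\delta N')$ for a proportion $\delta/2$ of all $n$.
For $\delta=N^{-c}$ and $1\le m\le N^{\rho_0/2}$ this contradicts freeness, by Lemma~\ref{LeWeyl}(b).
The Erd\H os--Tur\'an inequality now gives (ii) for small $\rho$.

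\emph{The reduction step.}
Suppose that $d_k\ge1$.
Let $\rho'$ be sufficiently small in terms of $\rho$ and $K$.
Split the levels into groups of at most $\rho'\log N$ consecutive levels.
We can do this with $O(1/\rho')$ groups, their number being independent of $N$.
We shall replace $h_k$ by one direction of rank $d_k-1$ for each group, and distribute the list of $h_k$ accordingly.

Put $Z=N^{\rho/4d}$.
Choose $z\in[Z]^K$ and $x\in[Z^{1/4}]$ uniformly, independently of each other and of the state.
Put $n'=n+h\cdot z$ and $n''=n'-h_kz_k$.
For a group $\Gamma$ with highest level $j$, consider the two polynomials $t\mapsto R(n''+xh\cdot t)\theta_j$.
The coefficients of their nonlinear monomials of degree exactly $d_k$ in $t_k$ form a point $\xi_\Gamma$ of a torus whose dimension is bounded in terms of $K$, $d$ and $s$.
Divide this torus into cubes of side $1/\Lambda$, where $\Lambda=\lceil N^{C\rho'}\rceil$.
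By Lemma~\ref{LeWeyl}(c), applied to the centres, there is a positive integer $q_\Gamma\le N^{O(\rho')}$, depending only on the cube that contains $\xi_\Gamma$, such that
\[
\|q_\Gamma^{d_k}\xi_\Gamma\|\le N^{-\rho'}|A|^{-\rho'\log N}.
\]
The new base point is $n'$. The new directions are $xh_l$ for $l\ne k$, and $xq_\Gamma h_k$ for each $\Gamma$.
We may assume $q_\Gamma\le Z^{1/4}$ and $N^{\rho'}\le Z^{1/4}$.
Let us check that this is a state with exponent $\rho'$.

Each new coefficient is a combination of old ones with integer factors $O(Z^{2d})=O(N^{\rho/2})$.
The new coefficients that are required to be small involve only small old coefficients, except for the monomials of degree exactly $d_k$ in the variable of $\Gamma$ that contain no variable of another group.
For these, passing from $n'$ to $n''$ changes the coefficient by a combination of small old coefficients.
At $n''$ the coefficient is small by the choice of $q_\Gamma$, at all levels of the group, because $\theta_{j-1}=A\theta_j$.

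For (i), a fixed small displacement in the new directions adds a vector of size $O(Z^{3/4})$ to $z$.
Given the old state and $x$, its coordinates $l\ne k$ are constant, and its coordinate $k$ does not depend on $z_k$.
So the law of $z$ changes by $O(Z^{-1/4})$, and the old property (i) applies.

For (ii), put $Y=h_l\varphi'(n')$.
This is a polynomial in $z$ with constant term $h_l\varphi'(n)$.
Suppose that $1\le m\le N^{\rho/2}$ and $\Prob(\|mY\|\le Z^{-1/8})\ge2\delta$.
By the remark after Lemma~\ref{LeWeyl}, with probability at least $\delta$ there is $q\le\delta^{-C}$ with $\|qmh_l\varphi'(n)\|\le\delta^{-C}Z^{-1/8}$.
For $\delta=N^{-c}$ this contradicts the old property (ii).
So, with probability $1-O(N^{-c})$, we have $\|mY\|>Z^{-1/8}$ for all $1\le m\le N^c$, where $c$ does not depend on $\rho'$.

Fix the old state and $z$ in this event.
The coordinates of $\xi_\Gamma$ are monomials in $x$ of degree at least $2$.
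Lemma~\ref{LeWeyl}(a), applied to the linear coefficient, therefore gives
\[
\E_x\,e\bigl(mxY+\langle\mathbf k,\xi_\Gamma\rangle\bigr)\ll N^{-c}\qquad(0<|m|\le N^c)
\]
for all integer vectors $\mathbf k$, after decreasing $c$.
Majorize the indicator of each cube by a constant times a product of Fej\'er kernels of order $\Lambda$ and height $1$; these majorants have bounded sum.
On each cube $q_\Gamma$ is constant, and we majorize the condition $\|mq_\Gamma xY\|\le\eta$ by a Fej\'er kernel as well.
Expanding, we obtain for $m,1/\eta\le N^{\rho'}$
\[
\Prob_x\bigl(\|mq_\Gamma xY\|\le\eta\bigr)\ll\eta+N^{O(\rho')-c}\ll\eta .
\]
The same holds without the factor $q_\Gamma$. This proves (ii).

\emph{Conclusion.}
First give $h_1$ the list $\{(Q,i_*)\}$ and reduce its rank to $1$, keeping at each step only the direction that carries this pair.
Then all nonlinear coefficients for $(Q,i_*)$ are small, and later steps preserve this.
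Now give the single direction rank $d$ and the list of all pairs, and apply the reduction step until all ranks are $0$.
Each step replaces one direction by finitely many of lower rank, so the process terminates.
The ranks, the exponents and the numbers of directions that occur do not depend on $N$.
\end{proof}

\section{Elimination of Digits}\label{sec5}

For $1/2\le M\le N^{1/2}$ and $|a_m|,|b_n|\le1$ we consider the linear functional
\[
\cB(G)=\frac1N\sum_{M<m\le2M}\ \sum_{N/M<n\le2N/M}a_mb_nG(P(mn)).
\]
Fix $\eps_1>0$.
We say that $\cB$ is of \emph{type I} if $(b_n)$ is the indicator of a finite arithmetic progression, and of \emph{type II} if $M\ge N^{\eps_1}$.
In this section we assume that in type I the progression has at least $e^{-\sqrt{\log N}}N/M$ terms in the range of summation.

\begin{lemma}\label{LeWindow}
For every $\eps>0$ there is $\gamma\in(0,\eps)$ such that, for every integer $D\ge1$ and every sufficiently small $\eta>0$, there are $c>0$ and an integer $B$ with the following property.
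Let $w$ be a multiple of $B$ with $\gamma\log N\le w\le2\gamma\log N$.
Let $i$ be a multiple of $w$ with $N^\eps\le\lambda^i\le N^{d-\eps}$, and let $I=\{i,\dots,i+w-1\}$.
Then there is a real function $\Phi$ supported in $[-N^d,N^d]$ such that $\|\Phi\|_1\le e^{\sqrt\eta\,w}$,
\begin{equation}\label{eqPhi}
0\le\widehat\Phi\le\min\Bigl(1,\sum_{S\subset I,\ |S|\le\eta w}\ \prod_{j\in I\setminus S}(1-\Delta_j)^D\Bigr),
\end{equation}
and $\cB(f-f*\Phi)\ll N^{-c}$ for every orbit sequence $f$ and every $\cB$ of type I or II.
\end{lemma}

\begin{proof}
\emph{Step 1: the filter.}
Split $I$ into $H=w/B$ blocks of $B$ levels, and let $\nu_1,\dots,\nu_H$ be the corresponding measures of Lemma~\ref{LeGowers}.
For $S\subset[H]$ let $\nu_S$ be the convolution of the $\delta_0-\nu_k$ with $k\in S$ and the $\nu_k$ with $k\notin S$.
Then $\sum_S\nu_S=\delta_0$ and $\|\nu_S\|_1\le2^{|S|}$.
Put $\eta'=\eta/4D$ and
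\[
\Phi_1=\sum_{|S|\le\eta'H}\nu_S .
\]
Define $\Phi_2$ in the same way from the $w$ probability measures with transforms $(1-\Delta_j)^D$, $j\in I$, using the threshold $\eta w$.
Then $\Phi=\Phi_1*\Phi_2$ has the stated support and norm, and it satisfies \eqref{eqPhi}.

Put $\Sigma=\sum_{j\in I}\Delta_j(\alpha)$.
The value $\widehat\Phi_1(\alpha)$ is the probability of at most $\eta'H$ failures in independent trials with $\Sigma/B$ expected failures.
Likewise $\widehat\Phi_2(\alpha)$ is the probability of at most $\eta w$ failures when at most $D\Sigma$ are expected.
Distinguishing $\Sigma\ge2\eta'w$ from $\Sigma<2\eta'w$, Chernoff's inequality gives
\begin{equation}\label{eqsmall}
\widehat\Phi_1(1-\widehat\Phi_2)\ll N^{-c}.
\end{equation}
We shall estimate both parts of
\begin{equation}\label{eqdecomp}
f-f*\Phi=f*\Phi_1*(\delta_0-\Phi_2)+\sum_{|S|>\eta'H}f*\nu_S .
\end{equation}

\emph{Step 2: good values of $m$.}
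Let $J$ be the least multiple of $w$ with $\lambda^J\ge N^{d+1}$.
Parametrize the progression in type I, or the full range of $n$ in type II, as $n_0+W_0n$ with $n\in[N']$.
Thus $W_0=N^{o(1)}$ and $N'=N^{1-o(1)}/M$.
Put $Q(n)=P(m(n_0+W_0n))$.
In type II define $Q^*$ in the same way from a second value $m^*$.
In type I all references to $Q^*$ are to be ignored.

A \emph{frequency} of level $j$ and height $U$ is a number $\langle\mathbf k,\theta_j\rangle$ with $\mathbf k\in\Z^s$ and $|\mathbf k|\le U$.
Let $\xi\ne0$ be a frequency of a \emph{central} level $j$, by which we mean $N^{\eps/2}\le\lambda^j\le N^{d-\eps/2}$.
Let $\xi'$ be a frequency of any level $j'\ge0$.
If both have height $U=N^c$, with $c$ small in terms of $\eps$, then
\begin{equation}\label{eqDio}
\xi+\xi'=0\qquad\text{or}\qquad\|\xi+\xi'\|\ge N^{\eps/4-d}.
\end{equation}
Indeed, by \eqref{eqLiou} a nonzero frequency of level $j$ has size $\lambda^{-j}U^{O(1)}$.
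If $|j-j'|\ge C\log U$, this gives $|\xi+\xi'|\ge|\xi|/2$.
Otherwise $\xi+\xi'$ is a frequency of level $\max(j,j')$ and height $U^{O(1)}$.
This proves \eqref{eqDio} when $|\xi+\xi'|\le1/2$.
In the remaining case $\lambda^{j'}\ll U$.
Since $1=LA^{j'}\theta_{j'}$, the integer nearest to $\xi+\xi'$ can then be absorbed into $\xi'$ at height $U^{O(1)}$, and the first estimate applies.

Call $(m,m^*)$ \emph{good} if, for all such $\xi,\xi'$ of height $N^{\rho_0}$ with $j'\le J$, the polynomial $\xi Q+\xi'Q^*$ is free, and $(\xi+\xi')Q$ is free or zero.
For sufficiently small $\rho_0=\rho_0(\eps,\eps_1)$, all but a proportion $O(N^{-\rho_0})$ of the pairs are good.
To see this, fix $m^*$, $\xi$, $\xi'$ and the integer $q$ in the definition of freeness.
Suppose that the condition fails for a proportion $\delta=N^{-(2s+3)\rho_0}$ of all $m$.
Lemma~\ref{LeWeyl}(b) in the variable $m$ then gives $q'\le N^{O(\rho_0)}$ such that $\|q'\xi\|$, respectively $\|q'(\xi+\xi')\|$, is at most $N^{O(\rho_0)-d}$.
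If $M<\delta^{-C}$, which can happen only in type I, a single bad $m$ gives the same conclusion.
This contradicts \eqref{eqDio}.

We take $K$ and $\rho$ from Lemma~\ref{LeLin}, and we choose $\gamma$ small in terms of $\eps$, $\rho_0$ and $\rho$.
All functions in \eqref{eqdecomp} are bounded by $e^{O(w)}$, so the pairs that are not good are negligible.
Fix a good pair.

\emph{Step 3: a product formula.}
Translating $f$ changes only the constant term of $Q$.
We may therefore assume that $0$ is a cut point of level $J$ and that $Q(n)\ll\lambda^J$ on $[N']$.
Let $\zeta_w,\zeta_{2w},\dots,\zeta_J$ be independent and uniform in $[0,1]^s$. Define
\[
u_j(x)=\lfloor x\theta_j+\zeta_j\rfloor,\qquad\pi_j(x)=LA^ju_j(x)\qquad(j=w,2w,\dots,J),
\]
and $\pi_0(x)=x$.
The \emph{digits} of $x$ are $t_j(x)=\pi_j(x)-\pi_{j+w}(x)$ for $j=0,w,\dots,J-w$.

Let $\nu$ be one of the measures convolved with $f$ on the right of \eqref{eqdecomp}.
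Fixing the types of the tiles of levels $w,2w,\dots,J$, we write $f*\nu$ as a sum of $O(1)$ convolutions
\[
\sum_{p_w,\dots,p_J}G_0(x-p_w)G_w(p_w-p_{2w})\cdots G_{J-w}(p_{J-w}-p_J)G_J(p_J).
\]
Here $|G_j|\le1$ for $j\ne i$.
Moreover $G_i=1_\Omega*\nu$, where $\Omega$ is the set of positions of the tiles of level $i$ and of one type inside a tile of level $i+w$.

Suppose that $x\ll\lambda^J$.
In a nonzero term, $x-p_j\ll\lambda^j$, and $p_j$ is a sum of $O(\log N)$ numbers $\pm\ell_{j'}(v)$ with $j'\ge j$.
By \eqref{eqsplit}, $p_j-\pi_j(x)=LA^ju$ for an integer vector $u\ll\log N$.
Summing over these differences, we write $(f*\nu)(x)$ as a sum of $(\log N)^{O(1)}$ products
\begin{equation}\label{eqproduct}
G_J(\pi_J(x))\prod_jG_j(t_j(x)),
\end{equation}
where the $G_j$ have been translated by amounts independent of $x$ and $\zeta$.

\emph{Step 4: the first part of \eqref{eqdecomp}.}
We have $t_i(x)=LA^iu$ with
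\[
u=u_i(x)-A^wu_{i+w}(x)=A^w\bigl(\{x\theta_{i+w}+\zeta_{i+w}\}-\zeta_{i+w}\bigr)+O(1).
\]
The $E$-component of $u$ is bounded, so $t_i(x)$ determines $u$.
For fixed $\zeta$ it therefore confines $\{x\theta_{i+w}+\zeta_{i+w}\}$ to a slab of width $O(\lambda^{-w})$.
By goodness, Lemma~\ref{LeWeyl}(a) and the Erd\H os--Tur\'an--Koksma inequality, the points $Q(n)\theta_{i+w}$ have discrepancy $O(\lambda^{-sw})$ if $\gamma$ is small.
Covering the slab by cubes of side $\lambda^{-w}$, we see that $t_i(Q(n))$ takes each value with frequency $O(\lambda^{-w})$.
For $\nu=\Phi_1*(\delta_0-\Phi_2)$, Parseval's identity and \eqref{eqsmall} now give
\[
\E_n|G_i(t_i(Q(n)))|\ll\lambda^{-w/2}\|1_\Omega*\nu\|_2\ll N^{-c}.
\]
By \eqref{eqproduct} this settles the first part.

\emph{Step 5: shifts that change one digit.}
Put $\delta=e^{-8H}$. We take $B$ so large that $\delta\ge\lambda^{-w}$.
Let
\[
\cT=\{LA^iu:\ u=b\theta+u'\in\Z^s,\ |b|\le\delta\lambda^w,\ u'\in E,\ |u'|\le\delta\}.
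\]
A symmetric convex body contains at least $2^{-s}$ times its volume in lattice points, so $|\cT|\gg\delta^s\lambda^w$.
For fixed integers $x,x'$, the following statements hold with probability $1-O(\delta)$ in $\zeta$.
\begin{enumerate}
\item[(A)] If $\tau\in\cT$, then $t_i(x+\tau)=t_i(x)+\tau$, and $t_j(x+\tau)=t_j(x)$ for $j\ne i$.
\item[(B)] If $\|(x'-x)\theta_{j+w}\|\ll|A|^{-2w}$, then $t_j(x')=t_j(x)$.
\end{enumerate}
For (A), \eqref{eqsplit} gives $\tau\theta_j=A^{i-j}u+O(\delta)$ for $j\le i$ and $\tau\theta_j=O(\delta)$ for $j\ge i+w$.
So $\pi_j$ increases by $\tau$ in the first case and is unchanged in the second.
For (B), let $u$ be the integer vector nearest to $(x'-x)\theta_{j+w}$.
Then $(x'-x)\theta_j=A^wu+O(\delta)$, so $\pi_j$ and $\pi_{j+w}$ both increase by $LA^{j+w}u$.
For $j=0$ we use here that $x'-x-LA^wu$ is an integer of size $O(\delta)$.

\emph{Step 6: the second part of \eqref{eqdecomp}.}
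Let $|S|>\eta'H$, and let $f^*$ be another orbit sequence. We claim that, for large $B$,
\begin{equation}\label{eqcorr}
\E_{n\in[N']}(f*\nu_S)(Q(n))\,f^*(Q^*(n))\ll e^{-5H},
\end{equation}
where in type I the second factor is omitted.
This suffices.
In type II we apply the Cauchy--Schwarz inequality in $n$, and expand one of the two factors $f*\nu_S$ into translates of $f$ at a cost $2^H$.
In both types we get $\cB(f*\nu_S)\ll e^{-2H}$, and the sum over $S$ is $\ll e^{-H}\le N^{-c}$.

Insert \eqref{eqproduct} for both factors in \eqref{eqcorr}, and consider one of the resulting products. It is bounded by $2^H$.
Number its digit factors other than $G_i(t_i(Q(n)))$ by $l=1,\dots,r-1$, and let factor $l$ depend on the digit $t_{j_l}(R_l(n))$, where $R_l\in\{Q,Q^*\}$.
The number $r$ is bounded in terms of $\gamma$.
Put $(R_0,j_0)=(Q,i)$.
Call $l$ \emph{near} if $R_l=Q$ and $|j_l-i|\le C_1w$, and \emph{far} otherwise.
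By \eqref{eqLiou} we can fix the integer $C_1$, independently of $\gamma$, so that no two nonzero frequencies of height $|A|^{(4s+4)w}$ whose levels differ by more than $C_1w$ have sum zero.

Apply Lemma~\ref{LeLin} with $i_*=i+(C_1+1)w$.
Put $Z=N^{\rho/4d}$ and $\bar h_l=h_{k(R_l,j_l+w)}$.
By (ii), outside an event of probability $O(Z^{-1/8})=O(\delta)$, we have $\|h_k\varphi'(n)\|\ge Z^{-1/4}$ for all $k$ and for all free polynomials $\varphi$ of Step~2 with frequencies of height $|A|^{(2s+2)(2C_1+2)w}$.
Here, and in the error terms below, we use that $\gamma$ is small in terms of $\rho$.
Fix such $n$ and $h$.
For every $\tau\in\cT$, Lemma~\ref{Ledense} provides integers $y_l(\tau)$ of size at most $Z^{1/2}$ such that
\[
\bigl\|\bigl(y_l(\tau)\bar h_lQ'(n)-\tau\bigr)\theta_{i_*}\bigr\|\le|A|^{-(2C_1+2)w}
\]
if $l$ is near, and
\[
\bigl\|\bigl(y_l(\tau)\bar h_lQ'(n)-\tau\bigr)\theta_{i+w}\bigr\|\le|A|^{-2w},\qquad
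\bigl\|y_l(\tau)\bar h_lR_l'(n)\theta_{j_l+w}\bigr\|\le|A|^{-2w}
\]
if $l$ is far.

Let $z\in[Z]^K$ and $\tau_0,\dots,\tau_{r-1}\in\cT$ be uniform and independent, and set
\[
n^\circ=n+h\cdot z,\qquad n^+=n^\circ+\sum_l\bar h_ly_l(\tau_l),\qquad n^{(l)}=n^+-\bar h_ly_l(\tau_l).
\]
Passing from $n^\circ$ to $n^+$ translates $z$ by $O(Z^{1/2})$, independently of $z$.
By (i), we may therefore average our product over $n^+$ instead of $[N']$, with error $O(2^H\delta)$.

By (iii) and the choice of the $y_l$, the vector
\[
\Bigl(Q(n^+)-Q(n^\circ)-\sum_l\tau_l\Bigr)\theta_{i+w}
\]
is within $O(|A|^{-2w})$ of $\Z^s$.
The same is true of $(Q(n^+)-Q(n^{(l)})-\tau_l)\theta_{j_l+w}$ for near $l$, and of $(R_l(n^+)-R_l(n^{(l)}))\theta_{j_l+w}$ for far $l$.
By (A) and (B), with probability $1-O(\delta)$,
\[
t_i(Q(n^+))=t_i(Q(n^\circ))+\sum_l\tau_l,\qquad t_{j_l}(R_l(n^+))=t_{j_l}(R_l(n^{(l)}))\quad(l\ge1).
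\]
As $\lambda^J\ge N^{d+1}$, the factors $G_J$ may likewise be evaluated at $n^\circ$.
After fixing $n$, $h$, $z$ and $\zeta$, we are left with an average
\[
\mathcal S=\E_{\tau_0,\dots,\tau_{r-1}\in\cT}\,G_i(x_0+\tau_0+\dots+\tau_{r-1})\prod_{l=1}^{r-1}\psi_l,
\]
where $|\psi_l|\le1$ and $\psi_l$ does not depend on $\tau_l$.

For $t\in\Z^{r-1}$ put $\mathcal C(t)=\sum_x\prod_{\omega\in\{0,1\}^{r-1}}G_i(x+\omega\cdot t)$.
The Cauchy--Schwarz inequality in $\tau_1,\dots,\tau_{r-1}$ removes the $\psi_l$.
The result is nonnegative for each $\tau_0$, so we may extend $\tau_0$ to all of $\Z$. With $\tau,\tau'$ uniform in $\cT^{r-1}$, this gives
\[
|\mathcal S|^{2^{r-1}}\le\frac1{|\cT|}\E_{\tau,\tau'}\,\mathcal C(\tau'-\tau)\le\Bigl(|\cT|^{-r-1}\sum_t\mathcal C(t)^2\Bigr)^{1/2}.
\]
In other words, $|\mathcal S|\le|\cT|^{-\beta}\|1_\Omega*\nu_S\|_{U^r}$.

Finally we apply Lemma~\ref{LeGowers} to the $H$ blocks in turn, starting from $b_v\in\{0,\delta_0\}$.
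The supports satisfy its hypothesis with a constant $C_0$ independent of $B$.
We obtain $\|1_\Omega*\nu_S\|_{U^r}\le C^H\kappa^{|S|}\lambda^{\beta w}$, and so
\[
\mathcal S\ll\delta^{-s}C^H\kappa^{\eta'H}\le e^{-7H}
\]
if $\kappa$ is small and $B$ is correspondingly large.
The errors $O(2^H\delta)$ obey the same bound.
Summing over the $(\log N)^{O(1)}$ products proves \eqref{eqcorr}, and with it the lemma.
\end{proof}

\section{Sums of Type I and II}\label{sec6}

We now show that $\cB$ sees only the periodic part $f_k$ of $f$, defined in Lemma~\ref{Letwist}.

\begin{proposition}\label{Prmain}
For every $\eps_1>0$ there are arbitrarily small $\eps_2>0$ such that
\[
\cB(f-f_k)\ll\exp\bigl(-c\sqrt{\log N}\bigr)
\]
for every orbit sequence $f$, every $\cB$ of type I or II, and $\eps_2\log N\le k\le2\eps_2\log N$.
\end{proposition}

We need the corresponding standard estimate for characters.

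\begin{lemma}\label{LeBil}
Let $m$ and $n$ run over progressions with differences $W',W''$ and with $M_1,N_1$ terms, where $N_1\ge\delta^{-C}$.
Assume that either $M_1\ge\delta^{-C}$ and $|\E\,a_mb_ne(\alpha P(mn))|\ge\delta$, or that $m$ runs over all of $(M,2M]$ and $\E_m|\E_ne(\alpha P(mn))|\ge\delta$.
Then $\|q(W'W'')^d\alpha\|\le\delta^{-C}(M_1N_1)^{-d}$ for some $1\le q\le\delta^{-C}$.
\end{lemma}

\begin{proof}
In the first case apply the Cauchy--Schwarz inequality and Lemma~\ref{LeWeyl}(a) in $n$.
We find $m^*$ and $q'\le\delta^{-C}$ such that $\|q'W''^d\alpha(m^d-m^{*d})\|\le\delta^{-C}N_1^{-d}$ for a proportion $\delta^C$ of all $m$.
Now apply Lemma~\ref{LeWeyl}(b).
The second case is the same with $m^*=0$; if $M<\delta^{-C}$, absorb $m^d$ into $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prmain}]
We choose small constants $\eps_4,\eps_2,\eps_3,\eps$ in this order, and then small constants $c_1,c_2,c_3$ in this order. Put
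\[
W=g_k,\quad V=N^{\eps_3},\quad Y=N^d/V,\quad R=e^{c_1\sqrt{\log N}},\quad R_1=e^{c_2\sqrt{\log N}}.
\]
Then $W\le N^{O(\eps_2)}$.
By Lemma~\ref{Legcd}, $\gcd(q,g_j)=\gcd(q,W)$ for all $q\le V^2$ and $j\ge k$.

\emph{Step 1: a local reduction.}
Let $e_0=\lfloor c_3\sqrt{\log N}\rfloor$.
Call $l$ \emph{regular} if $p^{e_0}\nmid lP'(l)$ for all $p\in\cP$.
The other integers $l\le4N$ have density $O(e^{-ce_0})$.
By the mean square bound for the divisor function, the terms in which $mn$ is not regular are negligible.
Regularity depends only on the classes of $m$ and $n$ modulo $W_1=\prod_{p\in\cP}p^{e_0}\le R_1^{1/3}$.
Splitting into these classes, it suffices to prove the bound $O(R_1^{-1})$ when $mn$ is regular on the support of $\cB$.
In type I we may then assume that the progression has at least $N/(MR_1)$ terms.

\emph{Step 2: passing to few frequencies.}
Choose $D$ with $(1-c_0)^D\le\eps$.
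We apply Lemma~\ref{LeWindow} to all admissible windows $I$.
Their number is bounded in terms of $\gamma$.
Call the filters $\Phi^{(1)},\Phi^{(2)},\dots$ and their convolution $\Phi$.
We choose their parameters $\eta_l\le\eps$ in reverse order, so that the product of the norms $\|\Phi^{(l')}\|_1$ with $l'<l$ is at most $N^{c(\eta_l)/2}$.
For $w$ we take a common multiple of the numbers $B$.
Since
\[
f-f*\Phi=\sum_l(f-f*\Phi^{(l)})*\Phi^{(1)}*\dots*\Phi^{(l-1)},
\]
and since Lemma~\ref{LeWindow} holds for all translates of $f$, we obtain
\begin{equation}\label{eqfilter}
\cB(f-f*\Phi)\ll N^{-c}
\end{equation}
for all orbit sequences.

The windows cover all but $O(\eps\log N)$ of the levels up to $d\log_\lambda N$.
Insert $(1-\Delta_j)^D\le1_{\Delta_j<c_0}+\eps$ into \eqref{eqPhi}, expand, and use Lemma~\ref{LeEK}(a).
This gives $\int_0^1\widehat\Phi\ll N^{O(\sqrt\eps)-d}$.
Let $f^\flat$ be the restriction of $f$ to $[-CN^d,CN^d]$ for a large $C$, and let $G=f^\flat*\Phi$.
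Then $\cB(G)=\cB(f*\Phi)$, and
\[
|\widehat G|\le|\widehat{f^\flat}|,\qquad\|G\|_2^2\ll N^d,\qquad\|\widehat G\|_1\ll N^{O(\sqrt\eps)}.
\]

\emph{Step 3: major arcs.}
Let $\alpha$ run over the classes modulo $W^{-1}\Z$ of fractions with denominator at most $V$.
We represent each class by such a fraction, and we write $q(\alpha)$ for the denominator of $W\alpha$.
This is also the denominator of $g_j\alpha$ for all $j\ge k$, and it is coprime to $\cP$.
Take a smooth even $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put
\[
\psi_\alpha(x)=\frac WY\,\widehat\chi\Bigl(\frac xY\Bigr)e(\alpha x)1_{W\mid x},\qquad\text{so that}\qquad
\widehat\psi_\alpha(\xi)=\sum_{b\in\Z}\chi\Bigl(Y\Bigl(\xi-\alpha-\frac bW\Bigr)\Bigr).
\]
We have $\|\psi_\alpha\|_1\ll1$, and the $\widehat\psi_\alpha$ have disjoint supports.
Where $\sum_\alpha\widehat\psi_\alpha(\xi)\ne1$, Lemma~\ref{LeBil} gives $\cB(e(\xi\,\cdot))\ll V^{-c}$, with $c$ depending only on $P$. Hence
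\[
\cB(f)=\sum_\alpha\cB(G*\psi_\alpha)+O(N^{-c}).
\]
Let $J_0=\lfloor\frac d2\log_\lambda N\rfloor$ and $\Sigma(\alpha)=\sum_{k\le j<J_0}\Delta_j(\alpha)$.
We distinguish three cases.

\emph{Case 1: $q(\alpha)\le R$.}
There are at most $R^2$ such classes.
By \eqref{eqfilter} and the decay of $\widehat\chi$, we may replace $G$ by $f$.
The weight $\widehat\chi(x/Y)$ varies slowly on tiles of level $J_0$, so Lemma~\ref{Letwist} gives $f*\psi_0=f_k+O(N^{-c})$.
For the nonzero classes, Lemma~\ref{LeEK}(b) with $\alpha'=0$ gives $\Sigma(\alpha)\gg\log N/\log R$.
Then Lemma~\ref{Letwist} gives $f*\psi_\alpha\ll R^{-3}$ if $c_1$ is small.
So this case contributes $\cB(f_k)+O(R^{-1})$.

\emph{Case 2: $q(\alpha)>R$ and $\Sigma(\alpha)>\eps_4\log N$.}
On the support of $\widehat\psi_\alpha$ we have $\Sigma(\xi)=\Sigma(\alpha)+O(1)$.
Lemma~\ref{Letwist} therefore gives $\widehat G(\xi)\ll N^{d-c\eps_4}$ there.
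The supports have total measure $\ll V^3WN^{-d}$, so this case contributes $O(N^{-c})$.

\emph{Case 3: $q(\alpha)>R$ and $\Sigma(\alpha)\le\eps_4\log N$.}
We first count such classes with $U<q(\alpha)\le2U$.
Cut $[k,J_0)$ into segments of length $C\log U$.
On at least one segment, only $O(\eps_4\log U)$ jumps of $\alpha$ are nonzero.
By Lemma~\ref{LeEK}(b), this segment and the jumps on it determine the class.
So there are $\ll U^{O(\sqrt{\eps_4})}\log N$ classes.
It therefore suffices to prove
\begin{equation}\label{eqcase3}
\cB(G*\psi_\alpha)\ll R_1\,q(\alpha)^{-c}
\end{equation}
with $c$ depending only on $P$.

For $x\equiv b\bmod W$ we have $(G*\psi_\alpha)(x)=e(\alpha x)H_b(x)$.
Here $H_b$ is a function on $\R$ with spectrum in $[-2/Y,2/Y]$ and with $H_b'\ll V/Y$.
Divide $\R$ into intervals $I$ of length $Y$.
The Sobolev and Bernstein inequalities, followed by the sampling theorem, give
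\[
\sum_{b\bmod W}\sum_I\sup_I|H_b|^2\ll\frac1Y\sum_{b\bmod W}\int|H_b|^2=\frac WY\|G*\psi_\alpha\|_2^2\ll WV .
\]
Fix $m$, $b$ and $I$.
The condition $P(mn)\in I$ confines $n$ to an interval of length $O(N/MV)$.
By Hensel's lemma, $P(mn)\equiv b\bmod W$ has $O(W_1^2)$ solutions $n\bmod W$ with $mn$ regular.
Consequently,
\begin{equation}\label{eqL2}
\frac1N\sum_{mn\text{ regular}}|(G*\psi_\alpha)(P(mn))|^2\ll R_1 .
\end{equation}

Split the range of $n$, and in type II also the range of $m$, into classes modulo $W$ and into intervals of relative length $\asymp V^{-3}$.
On each resulting box $H_b(P(mn))$ is constant up to $O(1/V)$; in type I this holds for each fixed $m$.
Apply Lemma~\ref{LeBil} to a box, with $\delta=q(\alpha)^{-c}$.
Its conclusion would give $\|q(W'W'')^d\alpha\|<1/V$, and hence $q(\alpha)\mid q(W'W'')^d$.
The part of $W'W''$ coprime to $\cP$ is $O(R_1)$.
So we would get $q(\alpha)\ll\delta^{-C}R_1^d$, which is impossible as $q(\alpha)>R$.
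Thus the exponential average in Lemma~\ref{LeBil} is less than $q(\alpha)^{-c}$ on every box.
Now \eqref{eqcase3} follows from \eqref{eqL2} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem~\ref{Thmain}}\label{sec7}

Fix a small $\eps_1>0$, take $\eps_2$ from Proposition~\ref{Prmain}, and put $k=\lceil\eps_2\log N\rceil$.
We may assume $g_k\le N^{1/2}$.
Let $G(n)=(f-f_k)(P(n))$.
Proposition~\ref{Prmain} applies, with this $k$, at all scales between $N^{2/3}$ and $N$.

Its case $M=1/2$ gives the first of the estimates
\begin{equation}\label{eqfinal}
\sum_{n\le N}G(n)\ll Ne^{-c\sqrt{\log N}},\qquad\sum_{n\le N}\Lambda(n)G(n)\ll Ne^{-c\sqrt{\log N}},
\end{equation}
where $\Lambda$ is the von Mangoldt function.
The second follows from Vaughan's identity \cite[Section~13.4]{IK} with both parameters equal to $N^{1/4}$.
Here logarithmic weights are removed by partial summation, the divisor-bounded coefficients are truncated at $e^{c'\sqrt{\log N}}$, and the condition $mn\le N$ is removed by splitting into intervals of relative length $e^{-c''\sqrt{\log N}}$.
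For small $c'$ and $c''$, Proposition~\ref{Prmain} absorbs the losses.

Next let $\mathbf u$ be any bounded multiplicative function.
Let $p$ run over the primes in $[N^{2\eps_1},N^{1/4}]$, and put $\mathcal L=\sum1/p\asymp\log(1/\eps_1)$.
The Tur\'an--Kubilius inequality gives, as in K\'atai's argument \cite{Katai},
\[
\sum_{n\le N}\mathbf u(n)G(n)=\frac1{\mathcal L}\sum_{pn\le N}\mathbf u(p)\mathbf u(n)G(pn)+O\bigl(N\mathcal L^{-1/2}\bigr)+o(N).
\]
The double sum splits into sums of type II. Hence
\begin{equation}\label{eqmult}
\limsup_{N\to\infty}\ \sup_{y\in X}\ \frac1N\Bigl|\sum_{n\le N}\mathbf u(n)G(n)\Bigr|\ll\bigl(\log(1/\eps_1)\bigr)^{-1/2},
\end{equation}
with an implied constant depending only on $\mathbf u$.

It remains to treat $f_k$.
By Lemma~\ref{Legcd}, only finitely many primes divide some $g_j$.
Let $\mathcal Z$ be the product of the corresponding rings $\Z_p$, with its Haar measure.
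The functions $f_j$ form a bounded martingale on $\mathcal Z$, and changing $y$ only translates this martingale.
It converges in $L^1$, and the image of Haar measure under $P$ is absolutely continuous.
Therefore
\[
\sup_{y\in X}\ \sup_{j\ge j_1}\int_{\mathcal Z}|f_j-f_{j_1}|(P(z))\,dz\longrightarrow0\qquad(j_1\to\infty).
\]
Since $g_k\le N^{1/2}$, the average of $|f_k-f_{j_1}|(P(n))$ over $n\le N$ is bounded by a constant times this quantity.
By the Brun--Titchmarsh inequality the same holds for the average over the primes, up to $o(1)$.

So, with an arbitrarily small error, we may replace $f_k$ by the periodic function $f_{j_1}$, whose period is fixed.
For this function both averages in \eqref{eqTh1} converge, by the prime number theorem in progressions, and \eqref{eqTh2} holds by aperiodicity.
Together with \eqref{eqfinal}, and with \eqref{eqmult} for $\eps_1\to0$, this proves the first part of the theorem.

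Finally, by Lemma~\ref{Letwist} the value $f_k(0)$ is a continuous $T^{g_k}$-invariant function of $y$.
If the system is totally ergodic, it follows that $f_k=\int F$ identically.
The remaining assertions then follow directly from \eqref{eqfinal}, partial summation and \eqref{eqmult}.\qed

\begin{proof}[Proof of Corollary~\ref{CorFib}]
We may assume that the automaton reads the most significant digit first, ignores leading zeros, and remembers the last digit it has read.
Map each state to the list of its successors under the digits that may follow.
This defines a substitution whose length sequences are Fibonacci numbers, and $(x_n)$ is a coding of its fixed point.
A power of this substitution splits the closed strongly connected components of its graph into primitive substitutions, and these are Pisot--Salem.

From every state a path of bounded length leads into a closed component.
So the proportion of other letters in the $j$-th iterate of the initial letter tends to $0$.
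Given $\eps>0$, we can therefore divide $[0,P(N)]$ into $O_\eps(1)$ intervals such that, apart from intervals of total length $O(\eps P(N))$, the sequence agrees on each interval with some $F(T^ny)$, where $y$ lies in one of finitely many Pisot--Salem subshifts and $F$ is the coding.
The exceptional intervals contain $P(n)$ for $O(\eps^{1/d}N)+O_\eps(1)$ values $n\le N$.
On the other intervals we apply \eqref{eqTh2}, which is uniform in $y$, and then we let $\eps\to0$.
\end{proof}

\section{Possible extensions}

Theorem~\ref{Thmain} does not cover all primitive substitutions. We close with three questions.
\begin{enumerate}
\item Does the theorem remain true when $\lambda$ has a conjugate outside the unit disc?
Lemma~\ref{LeGowers} holds for every primitive substitution.
However, the number of products in \eqref{eqproduct} then grows like a power of $N$, which our savings cannot absorb.
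\item Does it hold along $\lfloor n^c\rfloor$ for every $c>1$?
This would require a version of Lemma~\ref{LeLin} for Taylor polynomials of smooth functions.
\item Can the dependence on the degree be made reasonable?
The compactness argument in Lemma~\ref{LeGowers} and the iteration in Lemma~\ref{LeLin} give no useful value for the constant in the error term.
\end{enumerate}

\end{document}
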